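\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Asy}{Asy}

\title{Borel Singularities of the Heat Kernel and Complex Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a real analytic Riemannian manifold, the Borel transform of the short-time heat expansion converges near the origin. Kontsevich conjectured that its singularities come from complex geodesics. We prove this for geodesically complete complexifications and almost all real endpoints: every singularity is the action of a complex geodesic or a limit of such actions, and every isolated singularity is logarithmic with an integer Stokes constant. For arbitrary endpoints, continuation holds once actions at infinity are added. We deduce resurgence on compact normal homogeneous spaces and on irreducible symmetric spaces. Two counterexamples show that neither completeness nor the restriction to almost all endpoints can be dropped.
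\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines where the Borel transform of a heat-kernel expansion can be singular, and what its isolated singularities look like. We first recall the problem, in the form given to it by Li, Li and Tang \cite{LLT}.

\subsection{Heat asymptotics and holomorphic geodesics}
Let $(M,g)$ be a real analytic Riemannian manifold of dimension $n$, with Laplacian $\Delta\ge0$. For nearby points $a,b$,
\[
K(\tau;a,b)\sim(4\pi\tau)^{-n/2}e^{-d(a,b)^2/4\tau}\sum_{j\ge0}u_j(a,b)\tau^j .
\]
By \cite[Theorem 1.1]{LLT}, the Borel transform $\widehat u(\zeta)=\sum u_j\zeta^j/j!$ converges near $\zeta=0$. In the language of the wave equation, this local statement goes back to Hadamard \cite{Had}. Two conjectures concern what lies beyond the disc of convergence.
\begin{itemize}
\item The singularities of $\widehat u$ should correspond to actions of holomorphic geodesics from $b$ to $a$ in a complexification of $M$. This is due to Kontsevich \cite{Kon}; see \cite[Conjecture 1.2]{LLT} and the wider program of \cite{KS}.
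\item The alien derivative at such a singularity should be an integer multiple of the formal heat solution of the corresponding geodesic \cite[\S2.6]{LLT}.
\end{itemize}
To our knowledge, the evidence so far rests on explicit formulas. It covers hyperbolic spaces \cite{Du,LLT}, the two-sphere \cite{LLT}, and the sub-Riemannian Heisenberg groups, treated in detail by Tang \cite{Tang}. The general statement in \cite[\S2.5]{LLT} assumes both the continuation and the geometric form of the singularity.

Let $(X,g)$ be a complexification of $(M,g)$, so that $g$ is a holomorphic metric on $X$. We call $X$ \emph{complete} if $\exp_x$ is defined on all of $T_xX$ for every $x\in X$. This is our precise form of the standing Assumption 1 of \cite{LLT}. Fix $b\in M$. The \emph{action} and the \emph{momentum} of a geodesic $\gamma:[0,1]\to X$ are
\[
E(\gamma)=\tfrac14g(\dot\gamma,\dot\gamma),\qquad
\xi(\gamma)=\tfrac12g(\dot\gamma(1),\cdot).
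\]
For $a\in X$, set
\begin{align*}
\Crit(a)&=\{E(\gamma):\gamma(0)=b,\ \gamma(1)=a\},\\
\Asy(a)&=\{\lim E(\gamma_j)\in\C:\gamma_j(0)=b,\ \gamma_j(1)\to a,\ \dot\gamma_j(0)\to\infty\}.
\end{align*}

If $\gamma$ is a geodesic from $b$ to $a$ with nonconjugate endpoints, the nearby geodesics from $b$ are parametrized by their endpoint $x$. They form the \emph{sheet} of $\gamma$. Their action $S_\gamma(x)$ is holomorphic, and $\dd S_\gamma$ is their momentum. Continuing the heat coefficients in the initial velocity gives a formal heat solution
\[
\widetilde K_\gamma=(4\pi\tau)^{-n/2}e^{-S_\gamma(x)/\tau}\sum_{j\ge0}u_{\gamma,j}(x)\tau^j ,
\]
which is well defined up to sign (Lemma \ref{lem:period}). Its leading coefficient $u_{\gamma,0}$ is the inverse square root of the Jacobian of $\exp_b$, so it does not vanish. We write the Borel transform in the action variable $w$:
\[
F_\gamma(x,w)=\sum_{j\ge0}\frac{u_{\gamma,j}(x)}{j!}\bigl(w-S_\gamma(x)\bigr)^j .
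\]
For the minimal real geodesic, $F_\gamma(a,w)=\widehat u(w-d(a,b)^2/4)$. A \emph{branch} is a germ in $(x,w)$ obtained by continuing $F_\gamma$ along a path in $\{a\}\times\C$.

\subsection{Borel singularities and Stokes constants}
The expected local form of a branch $F$ near the action of a nonconjugate geodesic $\gamma'$ is
\begin{equation}\label{eq:log}
F=\frac{\kappa}{2\pi i}\,F_{\gamma'}\log\bigl(w-S_{\gamma'}(x)\bigr)+\text{holomorphic},
\qquad\kappa\in\Z .
\end{equation}
The variation of $F$ is then $\pm\kappa F_{\gamma'}$. For the path that defines the pointed alien operator in \cite{LLT}, this says that
\[
\dot\Delta^+_{E(\gamma')-E(\gamma)}\widetilde K_\gamma=\pm\kappa\,\widetilde K_{\gamma'} .
\]
Our first theorem holds for all endpoints.

\begin{thm}\label{thm:all}
Let $X$ be complete, let $a\in X$, and let $\gamma$ be a nonconjugate geodesic from $b$ to $a$.
\begin{enumerate}
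\item The series $F_\gamma$ converges near $(a,E(\gamma))$. Every branch continues along every path that avoids $\Crit(a)\cup\Asy(a)$ after its initial point.
\item Suppose that $\omega\notin\Asy(a)$ is the action of exactly one geodesic $\gamma'$ from $b$ to $a$, and that $\gamma'$ is nonconjugate. Then every branch based sufficiently close to $\omega$ has the form \eqref{eq:log}.
\end{enumerate}
\end{thm}

For almost all real endpoints, the set $\Asy(a)$ can be removed from the statement.

\begin{thm}\label{thm:ae}
Let $X$ be complete. For almost every $a\in M$, the geodesics from $b$ to $a$ are nonconjugate, they have distinct actions, and each of them, say $\gamma$, has the following properties.
\begin{enumerate}
\item Every singularity of a branch of $F_\gamma$ is a limit of singularities of the form \eqref{eq:log} with $\kappa\neq0$. In particular, every branch continues along every path that avoids $\overline{\Crit(a)}$ after its initial point.
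\item Every isolated singularity of a branch is the action of a geodesic $\gamma'$ from $b$ to $a$, and has the form \eqref{eq:log}.
\item Either $F_\gamma(a,\cdot)$ is entire, or its circle of convergence carries finitely many singularities, located at the actions of geodesics $\gamma_1,\dots,\gamma_k$. In the second case, let $\rho$ be the radius and put $\omega_l=E(\gamma_l)-E(\gamma)$. Then
\[
u_{\gamma,j}(a)=-\frac{(j-1)!}{2\pi i}\Bigl(\sum_{l=1}^k\kappa_l\,u_{\gamma_l,0}(a)\,\omega_l^{-j}+O(\rho^{-j}/j)\Bigr),
\qquad \kappa_l\in\Z\setminus\{0\}.
\]
\end{enumerate}
\end{thm}

We call $\widetilde K_\gamma$ \emph{resurgent} if every branch continues along all paths that avoid a fixed closed discrete subset of $\C$. The next result uses no formula for the heat kernel.

\begin{cor}\label{cor:hom}
Let $M=G/K$ and $X=G_\C/K_\C$, where $G$ is a connected linear group and the metric is induced by a multiple of the trace form.
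\begin{enumerate}
\item If $G$ is compact, then for almost every $a\in M$ all the $\widetilde K_\gamma$ are resurgent, and all their Borel singularities have the form \eqref{eq:log}.
\item If $M$ is an irreducible symmetric space of compact or noncompact type, then $\widetilde K_\gamma$ is resurgent for every $a\in X$ and every nonconjugate $\gamma$.
\end{enumerate}
\end{cor}

Without the two hypotheses of Theorem \ref{thm:ae}, the conjecture is false.

\begin{thm}\label{thm:counter}
Let $\gamma$ denote the minimal real geodesic from $b$ to a nearby point $a\in M$.
\begin{enumerate}
\item Let $M=(SU(2)\times SU(2))/U(1)$, with the complete complexification of Corollary \ref{cor:hom}. There are points $a\in M$ arbitrarily close to $b$ for which $F_\gamma(a,\cdot)$ has a singularity outside $\overline{\Crit(a)}$.
\item Let $M=\R^3$ with the metric $\dd x^2+\cosh^2x\,(\dd y_1^2+\dd y_2^2)$, and let $X$ be any complexification. For almost every $a\in M$ near $b$, the function $F_\gamma(a,\cdot)$ has an isolated singularity outside $\Crit(a)$.
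\end{enumerate}
\end{thm}

The metric in (2) is a complete Riemannian metric of nonpositive curvature, and it is algebraic in the coordinate $\sinh x$.

Two questions remain open. In the generality of Theorem \ref{thm:ae}, we do not exclude accumulation of singularities. Also, our integer $\kappa$ is an incidence number in finite-dimensional Morse theory, and we do not identify it with the count of path-space flow lines in \cite[Conjecture 1.3]{LLT}. Note that $\kappa$ may vanish: on hyperbolic three-space, $\widehat u$ is entire.

\subsection{Method}
In Section \ref{sec:model} we write $F_\gamma$ as a period on a space of broken geodesics. This space has a boundary, and a cycle cannot in general be kept away from it while $w$ moves and the endpoint stays fixed. However, every boundary obstruction can be avoided by a very small motion of the endpoint. In Section \ref{sec:discs} we therefore transport a whole family of cycles over a slowly shrinking ball of endpoints. Only geodesics of controlled momentum obstruct this transport. In Section \ref{sec:proofs}, pluripotential theory supplies the required momentum bound at almost every real endpoint. The second part treats the examples.

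Several ingredients are borrowed. Broken geodesics are the classical device of Morse and Bott \cite{Mil}, and the description of Borel transforms by vanishing cycles follows Pham \cite{Pham}. The transport argument is an elementary variant of the microlocal Morse lemma \cite{KaSch}. It was suggested by the sheaf quantization of Hamiltonian flows \cite{GKS}, and by the use of sheaves for one-dimensional WKB problems in \cite{GT}. Actions at infinity appear at nonreal endpoints of the Heisenberg group in \cite{Tang}. The singularity in Theorem \ref{thm:counter}(2) is a complex analogue of diffraction by a cone point \cite{CT}.

\part{Theory}

Throughout this part, $X$ is complete.

\section{A finite-dimensional model}\label{sec:model}

In this section we construct an exponential integral whose amplitude is holomorphic and independent of $\tau$, and whose saddle expansions are the $\widetilde K_\gamma$. We then choose a domain for it with a controlled boundary.

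\subsection{Broken geodesics}
Fix a Hermitian norm $\|\cdot\|$ on $TX$. Near the diagonal of $X\times X$, put
\[
v(x,x')=\exp_{x'}^{-1}x,\qquad \Phi(x,x')=\tfrac14g(v,v),
\]
and define the heat coefficients $u_j(x,x')$ by the transport equations. For each compact subset of $X$ there are $\rho,A,C>0$ such that, for $x'$ in this subset, $\exp_{x'}$ is biholomorphic on $\{\|v\|<4\rho\}$ and
\begin{equation}\label{eq:gevrey}
|u_j(x,x')|\le CA^jj!\qquad\text{for }\|v\|\le2\rho .
\end{equation}
The argument of \cite[\S2.2]{LLT} proves this at nonreal points too. Indeed, in normal coordinates the functions $U_j=u_j/u_0$ satisfy
\[
U_{j+1}(v)=-\int_0^1t^j\bigl(u_0^{-1}\Delta(u_0U_j)\bigr)(tv)\,\dd t ,
\]
and $j$ Cauchy estimates, each losing $\rho/j$ in the radius, give $|U_j|\le C^jj^{2j}/j!$.

Let $N$ be odd and put $x_0=b$. We consider points $p=(y,x_1,\dots,x_N)\in\C^2\times X^N$ whose \emph{steps} $v_k=v(x_k,x_{k-1})$ are short. Such a point gives a broken geodesic passing through $x_k$ at time $k/N$. Set
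\[
S_k=y\cdot y+N\sum_{l=1}^k\Phi(x_l,x_{l-1}),\qquad S=S_N,\qquad \Pi=(x_N,S).
\]
The fibres of $x_N$ have even dimension $m=n(N-1)+2$. Write $\xi_k^-$ and $\xi_k^+$ for the momenta with which the broken geodesic enters and leaves $x_k$. The first variation formula reads
\begin{equation}\label{eq:first}
\partial_{x_k}S=\xi_k^--\xi_k^+\quad(k<N),\qquad \partial_{x_N}S=\xi_N^- .
\end{equation}
So the critical points of $S$ on a fibre are the unbroken geodesics with $y=0$. We identify each such point with its geodesic. The kernel of the Hessian consists of the Jacobi fields vanishing at both ends, as in \cite[\S16]{Mil}. Thus the critical point is nondegenerate exactly when the geodesic is nonconjugate.

Define $A_j$ and $B$ by
\[
\prod_{k=1}^N\sum_{j\ge0}u_j(x_k,x_{k-1})(\tau/N)^j=\sum_{j\ge0}A_j\tau^j,
\qquad B=\sum_{j\ge0}\frac{A_j}{j!}(y\cdot y)^j .
\]
By \eqref{eq:gevrey}, $|A_j|\le C^N\binom{j+N-1}{j}(A/N)^jj!$. Hence $B$ is holomorphic for $|y\cdot y|<N/A$. Let $\nu$ be the volume form of $g$, with its sign continued from $b$ along the broken geodesic. Put
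\[
\Omega_0=\pi^{-1}N^{nN/2}(4\pi)^{-n(N-1)/2}\,B\,\dd y_1\wedge\dd y_2\wedge\nu(x_1)\wedge\dots\wedge\nu(x_{N-1}).
\]

Near a nonconjugate geodesic $\gamma$, the holomorphic Morse lemma with parameters gives coordinates $(x,z)$, with $x=x_N$ and $z\in\C^m$, such that
\begin{equation}\label{eq:morse}
S=S_\gamma(x)+z\cdot z,\qquad \Omega_0=h(x,z)\,\dd z\quad\text{on the fibres}.
\end{equation}
Such coordinates exist over any closed coordinate ball over which the sheet is defined, since the Hessian can be trivialized by parallel transport along rays. Put $\mu=m/2-1$. The period of $\Omega_0/\dd S$ over the vanishing sphere $\sqrt s\,S^{m-1}$ is
\[
P_\gamma(x,s)=\frac{s^\mu}2\int_{S^{m-1}}h(x,\sqrt s\,\theta)\,\dd\theta .
\]
Odd powers of $\sqrt s$ integrate to zero, so $P_\gamma$ is holomorphic near $s=0$.

\begin{lem}\label{lem:period}
The coefficients $u_j(\exp_bv,b)$ continue along every path of nonconjugate vectors $v\in T_bX$. The result depends on the path only through a common sign. For $\gamma$ nonconjugate and $N$ large,
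\[
\partial_s^\mu P_\gamma(x,s)=\pm F_\gamma\bigl(x,S_\gamma(x)+s\bigr).
\]
In particular, $F_\gamma$ converges.
\end{lem}

\begin{proof}
Fix a ball about $0$ in $T_bX$. Take $N$ so large that all geodesics with initial velocity in this ball lie in the domain of $S$ and $\Omega_0$. At a nonconjugate one, write $P_\gamma=\sum c_js^{\mu+j}/(\mu+j)!$. The saddle expansion of $\int e^{-S/\tau}\Omega_0$ is then
\[
e^{-S_\gamma/\tau}\tau^{m/2}\sum c_j\tau^j .
\]
So the $c_j$ are independent of the Morse coordinates up to a common sign, and they are locally holomorphic in $v=\dot\gamma(0)$.

Integration in $y\in\R^2$ replaces $(y\cdot y)^j/j!$ by $\pi\tau^{j+1}$. What remains is the $N$-fold convolution of the local heat expansion at time $\tau/N$. For small real $v$, the semigroup law and Laplace's method therefore give $c_j=\pm u_j(\exp_bv,b)$. This identity extends to small complex $v$. The nonconjugate vectors in the ball are the complement of an analytic hypersurface, so they form a connected set. All the assertions follow.
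\end{proof}

\subsection{Control of the boundary}
Fix a coordinate ball $U\Subset X$, whose coordinates extend to a neighbourhood of $\overline U$, and fix $R,T>0$. Put $\mathcal B=U\times\{|w|<T\}$. Call a geodesic \emph{slow} if it ends in $\overline U$ and $|\xi|\le R$ in these coordinates. Its starting point is arbitrary.

\begin{prop}\label{prop:model}
For large odd $N$, there are an open set $\mathcal Y\subset\Pi^{-1}(\mathcal B)$, on which $S$ and $\Omega_0$ are holomorphic, and finitely many smooth real functions $f_\alpha$ on $\mathcal Y$ with the following properties. Put
\[
Y=\{f_\alpha<0\text{ for all }\alpha\},\qquad \widehat Y=\{f_\alpha\le0\text{ for all }\alpha\}.
\]
\begin{enumerate}
\item The map $\Pi:\widehat Y\to\mathcal B$ is proper.
\item The set $Y$ contains every slow geodesic $\sigma$ from $b$ with $(\sigma(1),E(\sigma))\in\mathcal B$.
\item Near every other point $p\in\widehat Y$, there is a smooth $(1,0)$ vector field $V$ with
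\[
VS=1,\qquad |Vx_N|<1/R,\qquad Vf_\alpha=0\ \text{ whenever } f_\alpha(p)=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
By completeness, the slow geodesics form a compact family. Choose a smooth proper function $\chi:X\to[-1,\infty)$ that is negative along all of them. Let $R_1$ bound their speeds and $E_0$ the moduli of their actions. Put $T'=T+E_0+1$, and take $\rho,A$ as in \eqref{eq:gevrey} for the compact set $\{\chi\le1\}$.

Define $\mathcal Y$ by the conditions $\Pi\in\mathcal B$, $|y|^2<2T'$, $\|v_k\|<2\rho$ and $\chi(x_k)<1$. The constraints $f_\alpha\le0$ are
\[
|y|^2\le T',\qquad \|v_k\|^2\le\rho^2\ \ (1\le k\le N),\qquad
\chi(x_k)\le0,\ \ |S_k|^2\le T'^2\ \ (1\le k<N).
\]
If $N>2AT'$ and $N>R_1/\rho$, then $\Omega_0$ is holomorphic on $\mathcal Y$, and (1) and (2) hold.

For (3), call a constraint \emph{active} if it is an equality at $p$. We will move a single variable, on which at most one active constraint $f$ depends. Since $\partial f\ne0$ in that variable, it suffices to find $V$ at $p$. It then extends as a section of $\ker\partial f$ with $VS=1$.

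\smallskip
\noindent\textbf{Step 1. A step of maximal length is nearly null.}
Suppose that $\|v_k\|=\rho$. Since $|S_k|$ and $|S_{k-1}|$ are at most $T'$, we have $|g(v_k,v_k)|\le8T'/N$. Use $v_k$ as a coordinate for $x_k$, so that $\xi_k^-=\frac N2g(v_k,\cdot)$. The linear form $g(v_k,\cdot)$ has norm at least $c\rho$, with $c>0$ independent of $N$, and its value on $v_k/\rho$ is $O(1/N)$. For large $N$, its norm on the Hermitian complement of $v_k$ is therefore at least $c\rho/2$. This gives a $(1,0)$ vector $e$ at $x_k$ with
\begin{equation}\label{eq:long}
e\bigl(\|v_k\|^2\bigr)=0,\qquad \xi_k^-(e)=1,\qquad \|e\|\le C/N ,
\end{equation}
where $C$ is independent of $N$ and $p$.

\smallskip
\noindent\textbf{Step 2. The case $|\xi_N^-|>R$.}
We move $x_N$, which occurs only in the constraint on $v_N$. If this constraint is inactive, \eqref{eq:first} gives $V$ at once. If it is active, take $V=e$ from \eqref{eq:long}.

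\smallskip
\noindent\textbf{Step 3. The case $|\xi_N^-|\le R$.}
The last piece of the broken geodesic is part of a slow geodesic $\sigma$. Let $k\ge0$ be the least index such that the two agree on $[k/N,1]$. For $j\ge k$ we have $\chi(x_j)<0$ and
\[
|S_j|=|S-(1-j/N)E(\sigma)|<T',
\]
and for $j>k$ we have $\|v_j\|<\rho$.

If $k\ge1$, we move $x_k$. Only the constraint on $v_k$ can interfere. If it is inactive, we use $\xi_k^-\ne\xi_k^+$. If it is active, then $eS=1-\xi_k^+(e)=1+O(1/N)$, and a multiple of $e$ will do.

If $k=0$, then $y\ne0$, since $p$ is not one of the points in (2). We move $y$. Only the constraint $|y|^2\le T'$ can interfere. If it is active, then $|y\cdot y|=|S_0|<|y|^2$. So the forms $y\cdot\dd y$ and $\bar y\cdot\dd y$ are independent, and again $V$ exists.
\end{proof}

\section{Continuation along moving discs}\label{sec:discs}

We now transport cycles in the model and identify what can stop them. Put $\Omega=\Omega_0\wedge\dd x$, where $\dd x$ is the coordinate volume form in $x_N$, and put $\ell=m+2n$. All chains are finite smooth singular chains with integer coefficients.

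\subsection{Periods of chains}
An $(\ell+1)$-chain $\Gamma$ in $Y$ defines a distribution $J_\Gamma$ on $\mathcal B$ by
\[
\int_{\mathcal B}J_\Gamma\,\dd x\wedge\dd w\wedge\varphi=\int_\Gamma\Omega\wedge\Pi^*\varphi ,
\]
where $\varphi$ is a test form of type $(0,n+1)$. Since $\Omega$ is holomorphic of top degree, Stokes' formula gives
\begin{equation}\label{eq:stokes}
\int_{\mathcal B}J_\Gamma\,\dd x\wedge\dd w\wedge\bar\partial\varphi=\pm\int_{\partial\Gamma}\Omega\wedge\Pi^*\varphi
\end{equation}
for test forms $\varphi$ of type $(0,n)$. By Weyl's lemma, $J_\Gamma$ is holomorphic outside $\Pi(\partial\Gamma)$. Set $F_\Gamma=\partial_w^\mu J_\Gamma$.

In coordinates \eqref{eq:morse} over a closed ball $B_0$, and for small $\delta$, consider the $\ell$-dimensional cells
\[
C_\theta=\{x\in B_0,\ z\in e^{i\theta}\R^m,\ |z|\le\delta\}.
\]
Let $H$ be the hypersurface $w=S_\gamma(x)$ over the interior of $B_0$.

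\begin{lem}\label{lem:cells}
\begin{enumerate}
\item The chain $\Gamma=\bigcup_{0\le\theta\le\pi}C_\theta$, suitably oriented, satisfies $\Pi(\partial\Gamma)\cap H=\emptyset$ and $F_\Gamma=F_\gamma$ near $H$.
\item Suppose that $\partial\Gamma=\kappa C_\theta+Z$, and that $\Pi(Z)$ misses a given point of $H$. Near that point, and off the cut $w-S_\gamma(x)\in e^{2i\theta}\R_{\ge0}$,
\[
F_\Gamma=\pm\frac\kappa{2\pi i}F_\gamma\log\bigl(w-S_\gamma(x)\bigr)+\text{holomorphic}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $s=w-S_\gamma(x)$. In (1), the faces $\theta=0$ and $\theta=\pi$ cancel, because $-1$ preserves the orientation of $\R^m$. The other faces lie over $\partial B_0$ or over $|s|=\delta^2$. The fibre of $\Gamma$ over $(x,s)$ is the vanishing sphere, so $J_\Gamma=\pm P_\gamma$. Now apply Lemma \ref{lem:period}.

In (2), the cell $C_\theta$ is fibred by vanishing spheres over the cut. The right side of \eqref{eq:stokes} is thus $\pm\kappa$ times the integral of $P_\gamma\,\dd x\wedge\dd w\wedge\varphi$ over the cut. The function $(2\pi i)^{-1}P_\gamma\log s$ jumps by $P_\gamma$ across the cut. Hence, with the appropriate sign, $J_\Gamma\mp\kappa(2\pi i)^{-1}P_\gamma\log s$ is $\bar\partial$-closed, and so holomorphic. Apply $\partial_w^\mu$. No pole arises, since $P_\gamma$ is divisible by $s^\mu$.
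\end{proof}

\subsection{The first obstruction}
Let $\gamma$ be a nonconjugate geodesic from $b$ to $a$. Let $U$ be a coordinate ball centred at $a$, such that the sheet of $\gamma$ is defined near $\overline U$.

\begin{defn}
A \emph{family of discs} is a family
\[
D_t=\{(x,c_t(x)):|x-a|\le\eps_t\}\subset U\times\C,\qquad0\le t\le1 .
\]
Here $c_t$ is holomorphic near $\overline U$, and $c_0=S_\gamma$. Both $c_t$ and $\eps_t>0$ are continuous and piecewise smooth in $t$, and $\dot\eps_t<0$ on each closed piece.
\end{defn}

Continuation along a family of compact sets has its usual meaning: we ask for germs along these sets that are locally constant in $t$.

\begin{prop}\label{prop:key}
Suppose that $F_\gamma$ continues along $D_t$ for $t<t_*$, but not up to $t=t_*$. Suppose also that $|\dot c_t|\le L|\dot\eps_t|$ on $U$ for $t$ just below $t_*$.
\begin{enumerate}
\item There is a geodesic $\sigma$ from $b$ with
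\[
(\sigma(1),E(\sigma))\in D_{t_*},\qquad |\xi(\sigma)-\dd c_{t_*}(\sigma(1))|\le2L .
\]
\item The geodesic $\sigma$ is a limit of nonconjugate geodesics $\sigma_j$ from $b$ with the following property. There are times $t_j<t_*$ and sets $Q_j\to D_{t_*}$, where $Q_j$ is an ellipsoid in the coordinates $(x,w-c_{t_j}(x))$ with $D_{t_j}$ in its interior. The continuation along $D_{t_j}$ extends to this interior. The hypersurface $w=S_{\sigma_j}(x)$ is tangent to $\partial Q_j$ at $(\sigma_j(1),E(\sigma_j))$, and there the continuation has the form \eqref{eq:log}, with $\gamma'=\sigma_j$ and $\kappa\ne0$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Proposition \ref{prop:model} with
\[
T>1+\sup|c_t|,\qquad R>1+\sup\bigl(|\dd c_t|+2|\dot c_t|/|\dot\eps_t|\bigr),
\]
the suprema being over all $t$ and all $x\in U$. The model is now fixed. At a break time, $t$-derivatives are taken from the left.

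\smallskip
\noindent\textbf{Step 1. Thickening the discs.}
For small $r>0$ and much smaller $q=(q',q_0)\in\C^n\times\C$, put
\[
x^*=x-a-q',\qquad w^*=w-c_t(x)-q_0,\qquad e_t=\eps_t+r,
\]
\[
\Psi_t=\frac{|x^*|^2}{e_t^2}+\frac{|w^*|^2}{r^2}-1,\qquad Q_t=\{\Psi_t\le0\}.
\]
Then $Q_t$ is a compact subset of $\mathcal B$, with $D_t$ in its interior. Let
\[
\mathcal A_t=\{\Psi_t=0,\ \partial_t\Psi_t\le0\}
\]
be the part of the boundary that is not retreating. On $\mathcal A_t$ we have
\[
|x^*|^2|\dot\eps_t|/e_t^3\le|w^*||\dot c_t|/r^2 ,
\]
and in particular $w^*\ne0$. Define the \emph{slope} $\eta=-\partial_x\Psi_t/\partial_w\Psi_t$. It satisfies $|\eta-\dd c_t|=|x^*|r^2/(e_t^2|w^*|)$. If $|x^*|\ge e_t/2$, the displayed inequality bounds this by $2|\dot c_t|/|\dot\eps_t|$. If $|x^*|<e_t/2$, then $|w^*|\ge r/2$, and it is at most $r/e_t$. Thus, for small $r$,
\begin{equation}\label{eq:slope}
|\eta-\dd c_t|\le\max\bigl(2|\dot c_t|/|\dot\eps_t|,\ r/e_t\bigr)
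\quad\text{and}\quad|\eta|<R\qquad\text{on }\mathcal A_t .
\end{equation}

\smallskip
\noindent\textbf{Step 2. General position.}
A \emph{tangency} is a geodesic $\sigma$ from $b$ such that $\Psi_t=0$, $w^*\neq0$ and $\eta=\xi(\sigma)$ at the point $(\sigma(1),E(\sigma))$. We claim that, for almost every $q$ and all $t$, every tangency is nonconjugate and is a nondegenerate critical point of $\psi(x)=\Psi_t(x,S_\sigma(x))$.

Work on one smooth piece of the family, slightly extended in $t$. The tangency conditions are $2n+1$ real equations in $(\dot\sigma(0),t,q)$. They are submersive in $q$ alone, because $(x^*,w^*)\mapsto(\Psi_t,\eta-\dd c_t)$ is a submersion where $w^*\ne0$. Their solutions thus form a manifold of real dimension $2n+2$, which submerses onto the $(\dot\sigma(0),t)$-space. The conjugate solutions are therefore a null set in it, and so is their image in the $q$-space. By Sard's theorem, almost every $q$ is a regular value outside this image. For such $q$, the system $\psi=0$, $\dd\psi=0$ has invertible Jacobian in $(x,t)$. Since $\dd\psi=0$, this Jacobian is block triangular, and the Hessian of $\psi$ is one of its diagonal blocks. The claim follows. Fix such a $q$.

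\smallskip
\noindent\textbf{Step 3. Pushing the boundary of a chain.}
Call $t_1$ \emph{good} if $F_\gamma$ continues along $Q_t$ for $0\le t\le t_1$, and if for each such $t$ the continuation equals $F_{\Gamma_t}$ for a chain $\Gamma_t$ with $\Pi(\partial\Gamma_t)\cap Q_t=\emptyset$. The sheet of $\gamma$ is slow, so Lemma \ref{lem:cells}(1) shows that $0$ is good when $r$ is small. A chain that works at one time works at nearby times, and $t_*$ is not good. So the good times form an interval $[0,t_\#)$ with $0<t_\#\le t_*$.

Write $\Psi,Q,\mathcal A$ for the objects at time $t_\#$, and put $G=\Psi\circ\Pi$. Let $p\in\widehat Y\cap\Pi^{-1}(\mathcal A)$. If $p$ is not a slow geodesic, the field $V$ of Proposition \ref{prop:model}(3) satisfies
\[
VG=\partial_w\Psi\,(1-\eta\cdot Vx_N)\ne0
\]
by \eqref{eq:slope}. The real part of a suitable constant multiple of $V$ then increases $G$ and annihilates the constraints active at $p$. If $p$ is a slow geodesic, no constraint is active, and $\dd G(p)=0$ only when $p$ is a tangency. At a tangency, in the coordinates \eqref{eq:morse}, the quadratic part of $G$ is
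\begin{equation}\label{eq:hess}
\tfrac12\operatorname{Hess}\psi+2\re(\partial_w\Psi\;z\cdot z),
\end{equation}
which is nondegenerate. By properness, there are only finitely many tangencies $p_1,\dots,p_k$ over $\mathcal A$. Their images under $\Pi$ are distinct, since a geodesic is determined by its endpoint and momentum. Choose disjoint open Morse balls $N_l\subset Y\cap\{G>-\frac12\}$ for $G$ about the $p_l$.

Cover the compact set $\widehat Y\cap\Pi^{-1}(\mathcal A)\setminus\bigcup N_l$ by finitely many patches carrying the real fields just described. Take each patch so small that its field increases $G$ throughout, and that the constraints inactive at its centre stay inactive. Add the fields using nonnegative bump functions. The sum has compact support in $\mathcal Y$, and annihilates each $f_\alpha$ near $\{f_\alpha=0\}$. Its flow therefore preserves $Y$. The flow never decreases $G$, and its time-one map $\Theta$ sends $\widehat Y\cap\Pi^{-1}(\mathcal A)$ into the open set $\{G>0\}\cup\bigcup N_l$. By properness, the same holds with $\mathcal A$ replaced by some neighbourhood $\mathcal N\subset\{\Psi>-\frac12\}$ of $\mathcal A$.

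By the mean value theorem, every limit point of $Q\setminus Q_t$ as $t\uparrow t_\#$ lies in $\mathcal A$. So we may fix $t<t_\#$ such that $Q\setminus Q_t\subset\mathcal N$, and such that every $Q_{t'}$ with $t\le t'\le t_\#$ contains the core $\{\Psi<-\frac12\}$. Then $\Theta(\partial\Gamma_t)$ is an $\ell$-cycle in
\[
W=\bigl(Y\cap\{G>0\}\bigr)\cup\bigcup N_l ,
\]
and the flow joins it to $\partial\Gamma_t$ inside $\{G>-\frac12\}$.

\smallskip
\noindent\textbf{Step 4. The integer obstruction.}
By excision,
\[
H_\ell\bigl(W,Y\cap\{G>0\}\bigr)=\bigoplus_lH_\ell\bigl(N_l,N_l\cap\{G>0\}\bigr).
\]
The form \eqref{eq:hess} has $m+\lambda$ positive directions, where $\lambda\le2n$ is the number of positive directions of $\operatorname{Hess}\psi$. So $N_l\cap\{G>0\}$ has the homotopy type of $S^{m+\lambda-1}$. The $l$-th summand vanishes unless $\lambda=2n$. In that case it is $\Z$, generated by a small cell $C^{(l)}=C_\theta$ with $e^{2i\theta}\partial_w\Psi>0$. Indeed, $G$ has a nondegenerate minimum at $p_l$ on this cell.

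We can therefore add to $\Gamma_t$ a chain in $\{G>-\frac12\}$ and obtain a chain $\Gamma$ with
\[
\partial\Gamma=\sum_l\kappa_lC^{(l)}+Z,\qquad\kappa_l\in\Z,\qquad Z\subset\{G>0\}.
\]
The function $F_\Gamma$ is holomorphic in the interior of $Q$, and it equals $F_{\Gamma_t}$ on the core. Hence it is the continuation of $F_\gamma$.

If all $\kappa_l$ vanished, $t_\#$ would be good. So some $\kappa_l\ne0$. By Lemma \ref{lem:cells}(2), the continuation has the form \eqref{eq:log} at $\Pi(p_l)$, with $\kappa=\pm\kappa_l$. In particular, it is unbounded there. Moreover $t_\#<t_*$, since $D_{t_\#}$ lies in the interior of $Q$.

\smallskip
\noindent\textbf{Step 5. Passage to the limit.}
Let $r\to0$. For each $t_1<t_*$ and small $r$, the function $F_\gamma$ continues along the closed sets $Q_t$ with $t\le t_1$. By the unboundedness just noted, $t_\#>t_1$. Hence $t_\#\to t_*$. The geodesics $p_l$ are slow, so a subsequence converges to a geodesic $\sigma$. The bound in (1) follows from \eqref{eq:slope}.
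\end{proof}

\section{Location and type of the singularities}\label{sec:proofs}

The rest of the theory is function theory. We will use the following observation several times. Every branch is reached by families of discs of arbitrarily small radii: take $c_t=S_\gamma-E(\gamma)+\beta(t)$, where $\beta$ is a piecewise smooth path defining the branch. By linear interpolation, the last function $c_t$ may then be replaced by any holomorphic function with the same value at $a$.

\subsection{A single sheet}

\begin{lem}\label{lem:sheet}
Let $\gamma'$ be a nonconjugate geodesic from $b$ to $a$ whose sheet is defined near $\overline U$, and put $s=w-S_{\gamma'}(x)$. Suppose that $F_\gamma$ continues along a family of discs ending with $\{s=s_0,\ |x-a|\le\eps\}$, where $s_0\ne0$. Suppose that the sheet of $\gamma'$ contains every geodesic $\sigma$ from $b$ whose endpoint $x$ satisfies
\begin{equation}\label{eq:box}
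|x-a|\le\eps,\qquad|E(\sigma)-S_{\gamma'}(x)|\le|s_0|,\qquad
|\xi(\sigma)-\dd S_{\gamma'}(x)|\le50|s_0|/\eps .
\end{equation}
Then the continuation along the segment from $s_0$ to $0$ has the form \eqref{eq:log} near $(a,E(\gamma'))$.
\end{lem}

\begin{proof}
Extend the family by moving $s$ radially inwards from $s_0$ to a nonzero value, and then along a circular arc of angle at most $3\pi$. This path has length at most $11|s_0|$. Traverse it at constant speed, while the radius decreases linearly from $\eps$ to $\eps/2$. Proposition \ref{prop:key}(1) applies with $L=22|s_0|/\eps$. An obstructing geodesic would satisfy \eqref{eq:box} and lie off the sheet, so there is none. We obtain a holomorphic function $F$ on the domain
\[
\mathcal D=\{|x-a|<\eps/2,\ 0<|s|<|s_0|,\ |\arg(s/s_0)|<3\pi\},
\]
which is spread over the $(x,s)$-space.

Next move $s$ radially all the way to $0$, while the radius decreases linearly to $\eps/4$. If the continuation reaches $s=0$, then \eqref{eq:log} holds with $\kappa=0$. Otherwise, the geodesic $\sigma$ of Proposition \ref{prop:key} satisfies \eqref{eq:box}. So $\sigma$ lies on the sheet, and so does $\sigma_j$ for large $j$. The ellipsoid $Q_j$ is convex and tangent to $\{s=0\}$, so its interior lies in the part $|\arg(s/s_0)|<\pi$ of $\mathcal D$. Hence, for some integer $\kappa$, the function
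\[
F-\frac\kappa{2\pi i}F_{\gamma'}\log s
\]
extends holomorphically near a point $(x_j,0)$ with $|x_j-a|<\eps/2$. By the identity theorem, it is single-valued for all $|x-a|<\eps/2$ and small $s\ne0$. Its negative Laurent coefficients in $s$ vanish near $x_j$, and hence for all such $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Convergence was proved in Lemma \ref{lem:period}. Let $\omega\notin\Crit(a)\cup\Asy(a)$. Then some neighbourhood of $(a,\omega)$ contains no pair $(\sigma(1),E(\sigma))$ with $\sigma(0)=b$. Choose a disc $D$ about $\omega$ with $\{a\}\times\overline D$ in this neighbourhood. Apply Proposition \ref{prop:key}(1) to families of small radii. It shows that every branch based in $D$ continues along every segment in $D$, and so extends to $D$. Thus no continuation stops at $\omega$, which proves (1).

For (2), consider geodesics $\sigma$ from $b$ with $(\sigma(1),E(\sigma))\to(a,\omega)$. Their initial velocities are bounded, since $\omega\notin\Asy(a)$. So they converge to $\gamma'$, and eventually lie on its sheet. The hypothesis of Lemma \ref{lem:sheet} therefore holds whenever $|s_0|$ and $\eps$ are small.
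\end{proof}

\subsection{A one-sided Lipschitz bound}
We use the following theorem of Mattila and Melnikov \cite{MM}. If $\lambda$ is a finite measure on $\C$, then
\[
\sup_{r>0}\Bigl|\int_{|\zeta-a|\ge r}\frac{\dd\lambda(\zeta)}{a-\zeta}\Bigr|<\infty
\qquad\text{for almost every }a\in\R .
\]
The passage to several variables in the next proof is the argument of Sibony and Wong \cite{SW}.

\begin{lem}\label{lem:psh}
Let $\varphi\not\equiv-\infty$ be plurisubharmonic on a ball in $\C^n$ with real centre. For almost every real point $a$ of the ball, $\varphi(a)$ is finite, and there is $C$ such that
\[
\varphi(a+z)\le\varphi(a)+C|z|\qquad\text{for all small }z\in\C^n .
\]
\end{lem}

\begin{proof}
A subset of $\R^n$ of positive measure is not pluripolar, so $\varphi(a)$ is finite for almost every real $a$.

Suppose first that $n=1$. By the Riesz decomposition, we may assume that $\varphi=\int\log|\cdot-\zeta|\,\dd\lambda(\zeta)$, with $\lambda$ finite and positive. For almost every real $a$, the supremum above is finite. By the Hardy--Littlewood theorem, we may also assume that $\lambda\{|\zeta-a|\le r\}\le Cr$ for all $r$. Put $u=z/(a-\zeta)$, so that
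\[
\varphi(a+z)-\varphi(a)=\int\log|1+u|\,\dd\lambda .
\]
Where $|u|\le1$, use $\log|1+u|\le\re u+|u|^2/2$. Elsewhere use $\log|1+u|\le\log(1+|u|)$. The integral of $\re u$ is $O(|z|)$ by the Mattila--Melnikov bound. The other two integrals are $O(|z|)$ by the growth bound on $\lambda$.

For general $n$, apply this to the complexifications of real lines, and use Fubini's theorem. For almost every real $a$, we obtain $k>0$ and a compact set $\mathcal E\subset S^{n-1}$ of positive measure such that
\[
\varphi(a+\zeta e)\le\varphi(a)+k|\zeta|\qquad(e\in\mathcal E,\ \zeta\in\C,\ |\zeta|\le1/k).
\]
The set $\mathcal K=\{\zeta e:|\zeta|\le1,\ e\in\mathcal E\}$ is not pluripolar. By the Bernstein--Walsh inequality \cite{Kli}, there is $C_1$ such that every homogeneous polynomial $P$ of degree $j$ satisfies $|P(z)|\le(C_1|z|)^j\sup_{\mathcal K}|P|$. Since $\mathcal K$ is circled, the homogeneous parts of any polynomial $P$ are bounded on $\mathcal K$ by $\sup_{\mathcal K}|P|$. Hence $|P(z)|\le2\sup_{\mathcal K}|P|$ for $|z|\le1/(2C_1)$. Applying this to powers of $P$, we see that the polynomial hull of $\mathcal K$ contains this ball.

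A plurisubharmonic function on a ball obeys the maximum principle on the polynomial hull of any compact subset \cite[Theorem 4.3.4]{Hor}. Applying this to $a+t\mathcal K$ gives the lemma with $C=2C_1k$.
\end{proof}

\subsection{Almost every endpoint}

\begin{proof}[Proof of Theorem \ref{thm:ae}]
We use holomorphic coordinates in which $M$ is $\R^n$.

\smallskip
\noindent\textbf{Step 1. The exceptional set.}
The critical values of $\exp_b$ lie in countably many complex submanifolds of dimension less than $n$. These meet $M$ in a null set. The nonconjugate geodesics are covered by countably many sheets. If the actions of two sheets agree on a subset of $M$ of positive measure, then they agree on an open subset of $X$. There the momenta agree, and so do the geodesics. This proves the first two assertions of the theorem.

Consider pairs $(F,c)$, where $F$ is holomorphic near the graph $w=c(x)$ over a coordinate ball with real centre. We allow two kinds: either $(F,c)=(F_\gamma,S_\gamma)$, or $F$ is a continuation of some $F_\gamma$ and $c$ is a constant in $\mathbb Q+i\mathbb Q$. By the Poincar\'e--Volterra theorem, countably many such pairs represent every $F_\gamma$, and every branch based at a rational point, for all real $a$.

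For each pair, let $\rho(x)$ be the largest radius such that $F$ extends holomorphically near $\{x\}\times\{|w-c(x)|<\rho(x)\}$. By Hartogs' theorem, $-\log\rho$ is plurisubharmonic or identically $-\infty$. By Lemma \ref{lem:psh}, we may discard one more null set and assume the following for every pair: either $\rho(a)=\infty$, or
\begin{equation}\label{eq:cone}
\rho(x)\ge\rho(a)-C|x-a|\qquad\text{for }x\in X\text{ near }a .
\end{equation}

\smallskip
\noindent\textbf{Step 2. The circle of convergence.}
Suppose that $\rho(a)<\infty$, and let $|\omega-c(a)|=\rho(a)$. We claim that $F$ is either holomorphic at $(a,\omega)$, or of the form \eqref{eq:log} there.

If $\omega$ is the action of a geodesic $\gamma'$ from $b$ to $a$, then $\gamma'$ is unique, and we put $\Sigma=S_{\gamma'}$. Otherwise put $\Sigma\equiv\omega$. Choose
\[
\Lambda>2\bigl(C+|\dd(\Sigma-c)(a)|+1\bigr),\qquad
s_0=-\Lambda\eps\,\frac{\omega-c(a)}{\rho(a)} .
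\]
For small $\eps$ and $|x-a|\le2\eps$, inequality \eqref{eq:cone} gives $|\Sigma(x)+s_0-c(x)|<\rho(x)$. For small $\eps$, the disc $\{w=c(x),\ |x-a|\le2\eps\}$ is reached by a family of discs. By linear interpolation, so is $\{w=\Sigma(x)+s_0,\ |x-a|\le\eps\}$.

Consider \eqref{eq:box} with $\Sigma$ in place of $S_{\gamma'}$. The momentum bound is $50\Lambda$, which does not depend on $\eps$. By completeness, geodesics satisfying these inequalities as $\eps\to0$ have a subsequence converging to a geodesic from $b$ to $a$ with action $\omega$. If $\gamma'$ exists, they therefore lie on its sheet for small $\eps$, and Lemma \ref{lem:sheet} applies. If it does not, there are no such geodesics for small $\eps$, and Proposition \ref{prop:key}(1) continues $F$ radially to $w=\omega$. This proves the claim.

In particular, the circle $|w-c(a)|=\rho(a)$ carries a singularity of the form \eqref{eq:log} with $\kappa\ne0$.

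\smallskip
\noindent\textbf{Step 3. Conclusion.}
Suppose that continuation along a path stops at $\omega$, and let $\delta>0$. Choose a rational point $c$ very close to a late point of the path, with $|c-\omega|<\delta$. The branch at $c$ has $\rho(a)\le2\delta$, for otherwise it would continue through $\omega$. By Step 2, it has a singularity \eqref{eq:log} with $\kappa\neq0$ within $3\delta$ of $\omega$. This proves (1).

These logarithmic singularities are also singularities of the one-variable function $F(a,\cdot)$, because $u_{\gamma',0}(a)\ne0$. So $F(a,\cdot)$ cannot be continued through $\omega$ either. Thus continuation in $w$ alone and continuation in $(x,w)$ are possible along the same paths.

If $\omega$ is an isolated singularity and $c$ is close to it, then the circle of convergence about $c$ passes through $\omega$. So (2) follows from Step 2.

For (3), apply Step 2 to $(F_\gamma,S_\gamma)$. The singularities on the circle are isolated, hence finite in number. The coefficient of $\zeta^j$ in $\log(1-\zeta/\omega_l)$ is $-1/(j\omega_l^j)$, and Darboux's method gives the stated asymptotics.
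\end{proof}

\part{Case studies}

\section{Homogeneous spaces}

In this section we prove Corollary \ref{cor:hom}. We may take $b$ to be the base point. Let $\mathfrak m$ be the orthogonal complement of $\mathfrak k_\C$ in $\mathfrak g_\C$. The geodesics from $b$ are $t\mapsto e^{tv}K_\C$ with $v\in\mathfrak m$, so $X$ is complete. Their action is a fixed multiple of $\tr v^2$.

\subsection{Compact normal homogeneous spaces}
Part (1) of the corollary follows from Theorem \ref{thm:ae} and the next statement.

\begin{prop}\label{prop:discrete}
If $G$ is compact, then $\Crit(a)$ is closed and discrete for every $a\in X$.
\end{prop}

\begin{proof}
We may assume that $G\subset U(k)$. Write $a=g_0K_\C$. We use the o-minimality of $\R_{\mathrm{an},\exp}$, in the form of definable choice, monotonicity and cell decomposition \cite{vdDM}.

\smallskip
\noindent\textbf{Step 1. An identity for eigenvalues.}
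Let $\mathcal Z$ be the semialgebraic set of triples
\[
(v,h,P)\in\mathfrak m\times g_0K_\C\times U(k)
\]
such that $vh=hv$, and such that $v'=P^{-1}vP$ and $h'=P^{-1}hP$ are upper triangular. Let $\alpha,\lambda\in\C^k$ be the diagonals of $v'$ and $h'$. Along a $C^1$ curve in $\mathcal Z$ we have $h^{-1}\dd h\in\mathfrak k_\C$. With $\vartheta=P^{-1}\dd P$, this gives
\begin{equation}\label{eq:iso}
0=\tr(vh^{-1}\dd h)=\tr(v'h'^{-1}\dd h')+\tr\bigl(v'(h'^{-1}\vartheta h'-\vartheta)\bigr)
=\sum_j\alpha_j\frac{\dd\lambda_j}{\lambda_j}.
\end{equation}
The term containing $\vartheta$ vanishes because $v'$ and $h'$ commute. Put $L=(\log|\lambda_j|)_j\in\R^k$.

\smallskip
\noindent\textbf{Step 2. Bounded action implies bounded eigenvalues.}
A geodesic from $b$ to $a$ gives a point of $\mathcal Z$ with $h=e^v$ and $L=\re\alpha$. Suppose that $\sum\alpha_j^2$ stays bounded along a sequence of such geodesics, while $|\alpha|\to\infty$. Then $|L|^2-|\im\alpha|^2$ and $L\cdot\im\alpha$ are bounded. It follows that $|L|\to\infty$ and $|\alpha\cdot L|/(|\alpha||L|)\to1/\sqrt2$.

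So $|L|$ is unbounded on the definable subset of $\mathcal Z$ where $\alpha\neq0$ and $|\alpha\cdot L|\ge\frac12|\alpha||L|$. Choose a definable $C^1$ curve in this subset with $|L(t)|=t$ for large $t$. By monotonicity, $\alpha/|\alpha|$ and $L/t$ have limits $\alpha_\infty$ and $L_\infty$, and $\dot L\to L_\infty$. The bounded definable functions $\lambda_j/|\lambda_j|$ have derivatives tending to $0$. Dividing \eqref{eq:iso} by $|\alpha|$ gives $\alpha_\infty\cdot L_\infty=0$. This contradicts $|\alpha_\infty\cdot L_\infty|\ge\frac12$.

\smallskip
\noindent\textbf{Step 3. Finiteness.}
The matrix $e^v$ is a polynomial in $v$ whose coefficients are entire functions of the coefficients of the characteristic polynomial. Hence, for each $C$, the set
\[
\{v\in\mathfrak m:\ e^v\in g_0K_\C,\ |\alpha|\le C\}
\]
is definable. It has finitely many components, each connected by piecewise $C^1$ paths. By the first variation formula, the action is constant along such paths. With Step 2, this shows that every bounded set contains only finitely many actions.
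\end{proof}

\subsection{Symmetric spaces}
For part (2), let $\iota$ be the involution of $G_\C$. The continuous map $gK_\C\mapsto g\,\iota(g)^{-1}$ sends $e^vK_\C$ to $e^{2v}$. Let $e^{l_1},\dots,e^{l_k}$ be the eigenvalues of the image of $a$. A geodesic from $b$ that ends near $a$ has action
\[
c\sum_j(l_j'+2\pi im_j)^2,\qquad m_j\in\Z,
\]
where $c\ne0$ is fixed and $l_j'$ is close to $l_j$. The real part of the sum tends to $-\infty$ as $|m|\to\infty$. Hence
\[
\Crit(a)\cup\Asy(a)\subset\Bigl\{c\sum_j(l_j+2\pi im_j)^2:m\in\Z^k\Bigr\},
\]
which is closed and discrete. Theorem \ref{thm:all} completes the proof of Corollary \ref{cor:hom}. For $SL(k,\R)/SO(k)$, the eigenvalues of $v$ also sum to zero, and this confirms the list of possible singularities in \cite[\S2.5]{LLT}.

\section{Two counterexamples}

We finally prove Theorem \ref{thm:counter}. Multiplying a series by $e^{c\tau}$ or by $\tau^{\pm1/2}$ changes its Borel transform by differentiation, and by convolution with an entire function or with $\zeta^{-1/2}$. These operations and their inverses preserve continuation along a simple path from the origin. For $e^{c\tau}$, this holds along every path.

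\subsection{An action at infinity with real endpoints}
Give each factor $SU(2)$ the metric $-\frac12\tr$ of the unit sphere. Let $K=\{(k_\phi,k_\phi)\}$, where $k_\phi=\diag(e^{i\phi},e^{-i\phi})$. Let $b$ be the base point, and for small $\delta>0$ put
\[
a=(r,r)K,\qquad r=\begin{pmatrix}\cos\delta&\sin\delta\\-\sin\delta&\cos\delta\end{pmatrix}.
\]

\noindent\textbf{The singularity.}
The heat kernel of $M$ is a constant times the $K$-average of the heat kernel of $S^3\times S^3$. The distance $\psi$ from $1$ to $rk_\phi$ satisfies $\cos\psi=\cos\delta\cos\phi$. At distance $\psi$, the heat kernel of $S^3$ has the expansion $(4\pi\tau)^{-3/2}e^{\tau-\psi^2/4\tau}\psi/\sin\psi$. Putting $w=\psi^2/2$ and integrating near the minimum $\phi=0$, we get
\[
K(\tau;a,b)\sim c\,\tau^{-3}e^{2\tau}\int_{\delta^2/2}e^{-w/\tau}\,
\frac{\psi\,\dd w}{\sin\psi\,\sqrt{\cos^2\delta-\cos^2\psi}},\qquad c\ne0 .
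\]
Follow the real $w$-axis, with a small detour around the point where $\psi=\pi-\delta$. The density continues along this simple path until it meets a pole at $\psi=\pi$. So $F_\gamma(a,\cdot)$ is singular at $w=\pi^2/2$.

\smallskip
\noindent\textbf{The geodesics.}
Put $\varsigma=\diag(1,-1)$. A geodesic from $b$ to $a$ is a pair $v_1,v_2\in\mathfrak{sl}_2(\C)$ with
\[
\tr\bigl((v_1+v_2)\varsigma\bigr)=0,\qquad e^{v_1}=e^{v_2}=h=rk_\phi,\qquad\phi\in\C .
\]
Here $h\ne\pm1$. If $h$ is not diagonalizable, both $v_j$ are nilpotent and the action is $0$. Otherwise $h=\cos\psi+I\sin\psi$, with $I^2=-1$, $\tr I=0$ and $\sin\psi\ne0$. Then $v_j=\psi_jI$ with $\psi_j\in\psi+2\pi\Z$.

Since $\sin\psi\ne0$, we have $\psi_1+\psi_2\ne0$, and so $\tr(I\varsigma)=0$. It follows that $\tr(h\varsigma)=2i\cos\delta\sin\phi$ vanishes, and that $\cos\psi=\pm\cos\delta$. The action therefore has the form
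\[
\tfrac14\bigl((\delta+\pi k)^2+(\delta+\pi l)^2\bigr),\qquad k,l\in\Z .
\]
For all small $\delta>0$, this discrete set does not contain $\pi^2/2$. This proves Theorem \ref{thm:counter}(1).

\subsection{Diffraction by a complex cone point}
Let $M$ be as in Theorem \ref{thm:counter}(2). Write $b=(x',0)$ and $a=(x,y)$, and assume that $r=|y|>0$ is small. Below, $c$ denotes nonzero constants that may depend on $x$ and $x'$. Put
\[
Z(w)=\frac{\cosh2\sqrt w+\sinh x\sinh x'}{\cosh x\cosh x'},\qquad
L_\nu=-\partial_x^2+\frac{\nu^2+1/4}{\cosh^2x}.
\]

\noindent\textbf{The heat kernel.}
The metric $\dd x^2+\cosh^2x\,\dd s^2$ is the hyperbolic plane. After conjugation by $\sqrt{\cosh x}$ and Fourier transformation in $s$, its Laplacian is $L_\nu+\frac14$. The classical formula for its heat kernel (see \cite[\S3.1]{LLT}) therefore gives
\[
e^{-\tau L_\nu}(x,x')=\int_\R k_\tau(s)\cos(\nu s)\,\dd s,\qquad
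k_\tau(s)=c\,\tau^{-3/2}\int_0^\infty e^{-w/\tau}\bigl(Z(w)-\cosh s\bigr)_+^{-1/2}\dd w .
\]
Both sides of the first identity are entire in $\nu$, so it holds for all $\nu\in\C$.

After conjugation by $\cosh x$, the Laplacian of $M$ is $1+L_\nu$ with $\nu^2=\Delta_{\R^2}-\frac14$. For $s>0$, the operator $\sin(\nu s)/\nu$ on $\R^2$ is the Klein--Gordon propagator. Its kernel vanishes for $s<r$, and for $s>r$ it equals $h/2\pi$, where
\[
h=\frac{\cosh\bigl(\frac12\sqrt{s^2-r^2}\bigr)}{\sqrt{s^2-r^2}} .
\]
Put $Y=\cosh s$ and $Y_0=\cosh r$. Integration by parts in $s$ gives
\[
K(\tau;a,b)=c\,e^{-\tau}\tau^{-3/2}\int e^{-w/\tau}H'(Z(w))\,\dd w,\qquad
H(Z)=\int_{Y_0}^Z\frac{h\,\dd Y}{\sqrt{Z-Y}} .
\]
Here $H=0$ for $Z<Y_0$, and $H'$ includes the Dirac mass coming from the jump at $Y_0$. Thus the derivative of the Borel transform of $e^\tau\sum u_j\tau^j$ is $c\,H'(Z(w))$.

\smallskip
\noindent\textbf{The singularity.}
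The function $\tilde h=h\sqrt{Y-Y_0}$ is holomorphic on $\C\setminus(-\infty,-1]$. Near $Y=-1$ it is a holomorphic function of $\sqrt{Y+1}$. For $-1<Y<1$ we have
\[
\tilde h=\frac{\cos(p/2)}p\sqrt{Y_0-Y},\qquad p=\sqrt{r^2+\arccos^2Y},
\]
and $\arccos Y=\pi-\sqrt{2(Y+1)}+O(Y+1)$. The derivative of $\cos(p/2)/p$ at $p=\pi$ is nonzero. For small $r$, it follows that $\tilde h'\sim c\,(Y+1)^{-1/2}$ as $Y\downarrow-1$. Now
\[
H'(Z)=\int_0^1\tilde h'\bigl(Y_0+t(Z-Y_0)\bigr)\sqrt{\frac t{1-t}}\,\dd t .
\]
So $H'$ is holomorphic along $(-1,Y_0]$ and unbounded as $Z\downarrow-1$. By deforming the contour, $H'$ continues along all paths in a small punctured disc about $-1$.

The segment from $Y_0$ to $-1$ lifts to a path in the $w$-plane. This path runs along the real axis from $d(a,b)^2/4$ to $-\pi^2/4$, and then along $w=(t+i\pi)^2/4$, with $t$ real, to
\[
w_*(a)=\tfrac14(x+x'+i\pi)^2 .
\]
Hence $w_*(a)$ is an isolated singularity of $F_\gamma(a,\cdot)$.

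\smallskip
\noindent\textbf{No geodesic has this action.}
Let $X$ be any complexification. Suppose that $w_*(a)\in\Crit(a)$ for a set of real points $a$ of positive measure. As in Step 1 of the proof of Theorem \ref{thm:ae}, some sheet then has action identically equal to $w_*$. Its momentum is $\dd w_*$. So near $t=1$ its geodesics are the curves
\[
y=\text{const},\qquad x(t)=x-(1-t)(x+x'+i\pi).
\]
Vary the endpoint in the direction $\partial_{y_1}$. This gives a Jacobi field $J$ with $J(0)=0$, and with $g(J,J)=\cosh^2x(t)$ near $t=1$. Both sides of this identity are analytic in $t\in[0,1]$. At $t=0$ it reads
\[
0=\cosh^2(x'+i\pi)=\cosh^2x',
\]
which is impossible for real $x'$. This proves Theorem \ref{thm:counter}(2). \qed

\end{document}
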